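\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}
\def\cO{\mathcal{O}}\def\cJ{\mathcal{J}}\def\cG{\mathcal{G}}
\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\fP{\mathfrak{P}}
\def\ze{\zeta}\def\om{\omega}\def\la{\lambda}\def\be{\beta}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}

\begin{document}
\title{On odd powers in Lucas sequences\\ and the equation $x^p+y^p=z^q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $p>q$ be odd primes, $p\ge7$, such that $q$ does not divide the relative class number of the $pq$-th cyclotomic field. If $q$ has even order modulo $p$, we show that no non-degenerate Lucas sequence with rational characteristic roots has a $q$-th power at a positive index divisible by $p$. With no condition on the order, we show that $x^p+y^p=z^q$ has no solution in non-zero coprime integers, provided that $q\geq5$ is not a Wieferich prime. This analogue of Kummer's theorem on regular primes settles, among others, the signatures $(13,13,5)$, $(19,19,5)$, $(11,11,7)$ and $(13,13,11)$.
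\end{abstract}
Keywords: Lucas sequence, perfect powers, generalized Fermat equation, Chabauty's method

\section{Introduction}
Given non-zero coprime integers $P,Q$ for which $X^2-PX+Q$ has distinct roots $x,y$, the associated Lucas sequences are
\[ U_n(P,Q)=\frac{x^n-y^n}{x-y},\qquad V_n(P,Q)=x^n+y^n . \]
The squares among the Fibonacci numbers were found by Cohn~\cite{Co}, and the higher powers by Bugeaud, Mignotte and Siksek~\cite{BMS}. Much less is known when $P$ and $Q$ are themselves unknowns. Ribenboim and McDaniel~\cite{RM} treat squares when $PQ$ is odd and the roots are real. Bremner and Tzanakis~\cite{BT1,BT2} treat squares for all $P,Q$ and $n\le12$, and in~\cite{BT3} they list the corresponding problems for higher powers. Already when the roots are rational, these include the generalized Fermat equation of signature $(p,p,q)$,
\begin{equation}\label{fermat}
x^p+y^p=z^q,\qquad \gcd(x,y)=1,\quad xyz\ne0,
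\end{equation}
which should have no solutions for odd primes $p,q$.

Each signature with $p\ge5$ has finitely many solutions, by Darmon and Granville~\cite{DG}. There are none when $q=p$, by Wiles, or when $q=3$, by Darmon and Merel~\cite{DM}. For distinct $p,q\geq5$, the signatures $(5,5,7)$, $(5,5,19)$, $(7,7,5)$ were settled by Dahmen and Siksek~\cite{DS}, and a few more of the form $(5,5,q)$ by Stoll~\cite{St}; see the survey~\cite{RG}. Chen and Koutsianas~\cite{CK} treat $q=5$ under $2$-adic and $5$-adic conditions on the solution. The preprint~\cite{BM} claims the range $q>3\sqrt{p\log_2p}$. Effective forms of the $abc$ conjecture have just been announced (see~\cite{An1,An2}). They would leave finitely many solutions in all, but below a bound which is a tower of exponentials, so that they dispose of no small signature. We do not use them.

The closest earlier work is that of Mih\u{a}ilescu~\cite{Mi}. Under class number and size conditions like ours, he shows that a solution of (\ref{fermat}) has $q^2$ dividing $xy$, $x-y$ or $x+y$. With further hypotheses he excludes the last two possibilities. The case $q^2\mid xy$, in which the solution is $q$-adically close to a trivial one, is left open there. We close it here.

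As in the treatment of $U_{11}$ in~\cite{BT2}, we factorize over a cyclotomic field and use three of the factors to get a point on a curve. Our curves are twisted quotients of the Fermat curve of degree $q$. Their Mordell--Weil groups are not known, so we use Chabauty's method with only a $q$-descent as input. That idea is due to McCallum~\cite{Mc} for Fermat curves, and to Poonen and Stoll~\cite{PS,St} more generally. What makes it work for all $p,q$ at once is that different triples of factors give points on the \emph{same} curve, which approach the same base point from too many directions.

Section~\ref{red} reduces the problem to three cases, and Section~\ref{curves} bounds the number of directions. Sections~\ref{lucas} and~\ref{ferm} prove the two theorems below. Nothing is proved here about squares or about irrational roots, and we do not know that our class number hypothesis holds infinitely often.

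Let $p\ge7$ and $q\ge3$ be distinct primes. Call the pair $(p,q)$ \emph{regular} if $q$ does not divide the relative class number $h^-_{pq}$ of the $pq$-th cyclotomic field. We also require that
\begin{equation}\label{size}
q<p,\qquad\text{or else}\qquad 12q\le p(p-9)\ \text{ and }\ q\not\equiv\pm1 \pmod p .
\end{equation}

\begin{theorem}\label{T1}
Let $(p,q)$ be a regular pair satisfying \eqref{size}, with $q$ of even order modulo $p$. Let $P,Q$ be non-zero coprime integers with $P^2-4Q$ a non-zero square, and let $n$ be a positive multiple of $p$. Then neither $U_n(P,Q)$ nor $V_n(P,Q)$ is of the form $kz^q$ with $k,z\in\Z$ and $k$ free of prime factors $\equiv1\pmod p$.
\end{theorem}

\begin{theorem}\label{T2}
Let $(p,q)$ be a regular pair satisfying \eqref{size}, with $q\ge5$ and $2^{q-1}\not\equiv1\pmod{q^2}$. Then \eqref{fermat} has no solutions. In particular, $x^p+y^p=z^5$ has no solution in non-zero coprime integers for any prime $p\ge7$ with $5\nmid h^-_{5p}$.
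\end{theorem}

\noindent
The tables in~\cite{Wa} give the following regular pairs, among others.
\[
\begin{array}{cl|cl}
(p,q)&h^-_{pq}&(p,q)&h^-_{pq}\\ \hline
(7,3)&1&(29,5)&2^{14}\cdot281\cdot421\cdot757\\
(17,3)&5&(11,7)&2^8\cdot5\\
(7,5)&1&(17,7)&3^4\cdot5^3\cdot13\cdot97^2\\
(13,5)&2^6&(19,7)&2^2\cdot3^{10}\cdot13\cdot19\cdot37\cdot73\\
(19,5)&2^2\cdot13\cdot19\cdot109&(23,7)&3^2\cdot11\cdot67^3\cdot22111\cdot25873\\
(23,5)&3\cdot331\cdot45013&(13,11)&5^2\cdot7\cdot61^2\cdot661\cdot83701
\end{array}
\]
Theorem~\ref{T1} applies to all of them except $(19,5)$ and $(19,7)$. Theorem~\ref{T2} applies to the ten with $q\ge5$. As far as we know, nine of these ten signatures are new, the exception being $(7,7,5)$.

\section{Reduction of $U_p=p^ez^q$ to three cases}\label{red}
From now on $(p,q)$ is a regular pair satisfying (\ref{size}). Let $\ze$ and $\om$ be primitive $p$-th and $q$-th roots of unity, and put
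\[ \theta=\ze+\ze^{-1},\quad K=\Q(\ze),\quad K^+=\Q(\theta),\quad L=K(\om),\quad \fp=(1-\ze). \]
Let $K_q=K\otimes\Q_q=\prod_{\fq\mid q}K_\fq$, with ring of integers $\cO_q$, and let $\F=\cO_q/q\cO_q$. If $f$ is the order of $q$ modulo $p$, then $\F$ is a product of $s=(p-1)/f$ fields with $q^f$ elements. By (\ref{size}) we have $f\ge3$, and $f=6$ if $p=7$. So neither $\ze$ nor $\theta$ lies in $\F_q$ modulo any $\fq$.

A bar denotes the automorphism $\ze\mapsto\ze^{-1}$. Elements fixed by it are called real, and $X^-$ is the part of a module $X$ on which it acts as $-1$. Dimensions are over $\F_q$; thus $\dim\F^-=(p-1)/2$. Put $d=0$ if $f$ is even and $d=s/2$ if $f$ is odd. Then $K^+$ has $s-d$ primes above $q$, and
\begin{equation}\label{dimd}
\dim\{\pi\in\F^-:\pi^q=\pi\}=d .
\end{equation}

\begin{lemma}\label{class}
{\rm(a)} The class numbers of $L$ and $K$ are prime to $q$.\\
{\rm(b)} Let $F\subset L$ with $q\nmid[L:F]$. If $a\in F^*$ generates the $q$-th power of a fractional ideal of $L$, and is a $q$-th power in every completion of $F$ above $q$, then $a\in F^{*q}$.\\
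{\rm(c)} If all valuations of $a\in K^*$ away from $\fp$ are divisible by $q$, then $a\in\gamma K^{*q}$ with $\gamma$ a unit outside $\fp$, and $a/\bar a\in K^{*q}$.\\
{\rm(d)} If $q\ge5$, then $p\not\equiv1\pmod q$.
\end{lemma}
\begin{proof}
For (a), the reflection theorem~\cite[Theorem 10.11]{Wa} bounds the $q$-rank of the plus class group of $L$ by that of the minus class group, and $[L:K]$ is prime to $q$. In (b), the extension $L(a^{1/q})/L$ is unramified, hence trivial; now take the norm to $F$. The first claim of (c) follows from (a). The second holds because $\gamma/\bar\gamma$ is a root of unity of order dividing $2p$.

If $p\equiv1\pmod q$, then $L$ contains a cyclic extension $F$ of $\Q(\om)$ of degree $q$, ramified at $q-1$ primes. The units of $\Q(\om)$ modulo $q$-th powers have dimension $(q-1)/2$. So by Chevalley's ambiguous class number formula~\cite[Ch.~13, Lemma 4.1]{La}, $q^{(q-3)/2}$ divides the class number of $F$. Since $L/F$ is totally ramified above $p$, it divides that of $L$ too. This proves (d).
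\end{proof}

Every $a\in\cO_q^*$ can be written $a=\kappa^q(1+q\mu)$ with $\kappa,\mu\in\cO_q$. Setting $\psi(a)=\mu\bmod q$ defines a Galois-equivariant isomorphism $\psi:\cO_q^*/\cO_q^{*q}\to\F$. If $\sigma$ is the automorphism $\ze\mapsto\ze^q$, then $\psi(a)^q\equiv(\sigma a-a^q)/(qa^q)$. Note that $q$-th roots in $K_q$ are unique when they exist. We also need the polynomial
\[ \ell(X)=\frac{1-X^q-(1-X)^q}{q}\equiv\sum_{k=1}^{q-1}\frac{X^k}{k}\pmod q . \]

Consider now the equation
\begin{equation}\label{Up}
\frac{x^p-y^p}{x-y}=p^ez^q,\qquad e\in\{0,1\},\quad \gcd(x,y)=1,\quad xy(x^2-y^2)\neq0 .
\end{equation}
By symmetry assume $q\nmid x$, and put $t=y/x$. The factors $x-\ze^ay$ with $p\nmid a$ are pairwise coprime outside $\fp$, so
\begin{equation}\label{ideal}
(x-\ze^ay)=\fp^e\mathfrak{a}_a^q
\end{equation}
for ideals $\mathfrak a_a$. They are units at $q$. The next lemma is essentially~\cite[Theorem 2]{Mi}; we prove it in the form we need.

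\begin{lemma}\label{three}
There is $t_0\in\{0,1,-1\}$ with $t=t_0+q^r\tau$, where $r\ge2$ and $\tau\in\Z_q^*$.
\end{lemma}
\begin{proof}
Since $t\ne0,\pm1$, it suffices to show $t\equiv0,\pm1\pmod{q^2}$. By Lemma~\ref{class}(c), $\psi(1-\ze t)=\psi(1-\ze^{-1}t)$. If $q\mid t$, this reads $(t/q)(\ze-\ze^{-1})=0$ in $\F$, so $q^2\mid t$. Otherwise put $b=(t^q-t)/q$, so that
\[ \psi(1-\ze t)^q=\frac{b\ze^q+\ell(\ze t)}{1-\ze^qt}. \]
Equate this with its conjugate and clear denominators. Writing $s_k=\ze^k-\ze^{-k}$, we obtain in $\F$
\begin{equation}\label{first}
b\,s_q+\sum_{k=1}^{q-1}c_ks_k=0,\qquad c_k=\frac{t^k-t^{2-k}}{k}.
\end{equation}
Here $s_1,\dots,s_{(p-1)/2}$ are independent over $\F_q$, and $s_{p-k}=-s_k$. If $t\equiv\pm1\pmod q$, then every $c_k$ vanishes, so $q\mid b$ and $t\equiv\pm1\pmod{q^2}$. It remains to rule out $t^2\ne1$ in $\F_q$, for which $q\ge5$.

If $p\ge q+4$, the coefficient of $s_2$ is $c_2=(t^2-1)/2\neq0$.

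If $p=q+2$, put $S=t+t^{-1}$. The coefficient of $s_3$ is $c_3-c_{q-1}=(t^2-1)(S/3-1)$, so $S=3$. For $q=5$ this gives $t=-1$. For larger $q$, the coefficient of $s_4$ is
\[ c_4-c_{q-2}=(t^2-1)\Big(\frac{S^2-1}4-\frac S2\Big)=\frac{t^2-1}2\ne0. \]

Finally let $q>p$, and write $q\equiv\pm m_0\pmod p$ with $0<m_0<p/2$. One of the intervals $0<m<m_0$ and $m_0<m<p-m_0$ contains at least $(p-3)/3$ integers. On that interval the set of $j$ with $|m+jp|<q$ does not depend on $m$. It consists of $N<2q/p+1$ consecutive integers. The vanishing of the coefficient of $s_m$ says that
\[ t^m\sum_j\frac{a_j}{m+jp}+t^{-m}\sum_j\frac{b_j}{m+jp}=0, \]
where $a_j,b_j$ are independent of $m$, with $a_j=t^{jp}$ for $j\ge0$ and $a_j=-t^{2+jp}$ for $j<0$. Clearing denominators gives $t^mA(m)+t^{-m}B(m)=0$, with $A,B$ polynomials over $\F_q$ of degree less than $N$. The left side satisfies the linear recurrence with characteristic polynomial $(X-t)^N(X-t^{-1})^N$. As $2N\le(p-3)/3$ by (\ref{size}), it vanishes for all $m\in\Z$. Since $t\ne t^{-1}$, so does $A(m)$. But $A(-jp)\ne0$, because the $N$ numbers $jp$ are distinct modulo $q$ and $a_j\neq0$.
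\end{proof}

\section{Points on the curves $u(1-u)=cv^q$}\label{curves}
Let $c\in K^+$ be a unit outside $\fp$, and let $C$ be the smooth projective curve
\[ C:\quad u(1-u)=cv^q . \]
It has genus $g=(q-1)/2$, a single point $\infty$ at infinity, and good reduction outside $pq$. Let $J$ be its Jacobian. All cases of our problem but one will be reduced to the following statement.

\begin{proposition}
Let $Z_0=(u_0,v_0)\in C(K_q)$, where $u_0$, $1-u_0$, $1-2u_0$ lie in $\cO_q^*$ and $u_0(1-u_0)$ is real. Assume that $Z_0\in C(K)$ or that $Z_0$ is real. Let $r\ge2$, and let $Z_i=(u_i,v_i)$ be points of $C(K)$ with
\[ u_i\equiv u_0+q^r\xi_i\pmod{q^{r+1}},\qquad \xi_i\in\F . \]
Let $\Xi\subset\F^-$ be the $\F_q$-span of the elements $\xi_i-\bar\xi_i$.\\
{\rm(a)} Suppose that $u_0$ does not lie in $\F_q$ modulo any $\fq$. Then $\dim\Xi\le s$. If $f$ is even, the image of $\Xi$ in each residue field has dimension at most $1$.\\
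{\rm(b)} Suppose that $u_0=-1$ and $2^{q-1}\not\equiv1\pmod{q^2}$. Then $\Xi$ contains no non-zero element $\pi-\pi^q$ with $\pi\in\F^-$.
\end{proposition}

\subsection{Descent}
The automorphism $v\mapsto\om v$ makes the $q$-adic Tate module of $J$ free of rank one over $\Z_q[\om]$. Put $\la=1-\om$, $T=(0,0)$ and $T'=(1,0)$. Then $J[\la]$ has order $q$, and is generated by the $K^+$-rational point $[T-\infty]$. Let $\chi$ be the mod $q$ cyclotomic character. Since $\la^i$ maps $B_i=J[\la^{i+1}]/J[\la^i]$ isomorphically onto $J[\la]$, the Galois group of $K^+$ acts on $B_i$ through $\chi^{-i}$, for $0\le i\le q-2$. For $i\ge1$ this character is non-trivial on inertia at every $\fq$. Hence $A_i=J[q]/J[\la^i]$ satisfies
\begin{equation}\label{H0}
H^0(K_\fq,A_i)=0\quad(i\ge1),\qquad J(K_\fq)[q]=J[\la].
\end{equation}

\begin{lemma}\label{divide}
If $G\in J(K)$ satisfies $\bar G=-G$ and $G\in qJ(K_q)$, then $G\in qJ(K)$.
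\end{lemma}
\begin{proof}
Let $\cG$ be the Galois group of the maximal extension of $K$ unramified outside $pq$. The Kummer class of $G$ lies in $H^1(\cG,A_0)^-$. So it suffices to show that $H^1(\cG,A)^-\to\prod_\fq H^1(K_\fq,A)$ is injective for $A=A_0$.

First take $A=B_i$. Restriction to $L$ is injective, and turns a class in the kernel into a homomorphism $\varphi$ to $B_i$, unramified outside $p$. In an inertia group over $K^+$ at a prime above $p$, choose $\iota$ acting non-trivially on $K$. It acts trivially on $B_i$, so $\varphi(\iota\gamma\iota^{-1})=-\varphi(\gamma)$. If $\gamma$ lies in the same inertia group and fixes $L$, then $\varphi(\iota\gamma\iota^{-1})=\varphi(\gamma)$, because tame inertia is abelian. Thus $\varphi$ is unramified everywhere, and vanishes by Lemma~\ref{class}(a).

Now use $0\to B_i\to A_i\to A_{i+1}\to0$ and descending induction from $A_{q-1}=0$. A class in the kernel for $A_i$ dies in $A_{i+1}$, so it comes from $H^1(\cG,B_i)^-$. By (\ref{H0}) its preimage there is again trivial at every $\fq$, hence zero.
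\end{proof}

The function $h=u/(1-u)$ has divisor $qT-qT'$, and $h(\infty)=-1$. By Weil reciprocity, evaluation of $h$ on divisors gives homomorphisms $J(F)\to F^*/F^{*q}$ for $F=K$ and $F=K_\fq$; this is the descent map of Faddeev~\cite{Fa}. By the equation of $C$, the value of $h$ at any point other than $T,T'$ has valuation divisible by $q$ wherever $c$ is a unit. We therefore get a homomorphism
\[ \delta=\psi\circ h:\ J(K_q)\longrightarrow\F, \]
which commutes with conjugation. By Lemma~\ref{class}(c),
\begin{equation}\label{vanish}
\delta(G-\bar G)=0\qquad\text{for all }G\in J(K).
\end{equation}

\subsection{The local computation}
Write $4c=\kappa^q(1+q\mu)$ with $\kappa$ a Teichm\"uller unit, so that $\kappa$ and $\mu$ are real. With $Y=1-2u$ and $V=\kappa v$, the curve over $K_q$ is $Y^2=1-(1+q\mu)V^q$. Define the even polynomial $H$, of degree at most $2q$, by
\[ 1+qH(w)=w^{2q}-(1+q\mu)(w^2-1)^q;\qquad H\equiv\mu(1-w^{2q})-\ell(w^2)\pmod q. \]
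Then
\[ Z(w):\qquad V=1-w^{-2},\qquad Y=w^{-q}(1+qH(w))^{1/2} \]
embeds an open disc of radius greater than $1$ in $C$ at each $\fq$, with $Z(0)=\infty$. If $(V,Y)\in C(K_q)$ has $Y\in\cO_q^*$, then $Y^2\equiv(1-V)^q$. So this point is $Z(w)$ for the unit $w$ with $w^{-2}=1-V$ and $w^{-q}\equiv Y$.

In the rest of this section $m$ runs over $1,3,\dots,q-2$. The differentials
\[ \Omega_m=\tfrac12(1-V)^{(q-2-m)/2}\,\frac{dV}{Y}=w^{m-1}(1+qH)^{-1/2}\,dw \]
form a real basis of the regular differentials. Let $\log:J(K_q)\to K_q^g$ be the abelian logarithm in this basis. Its kernel is the torsion subgroup, and it commutes with conjugation. On an open disc in a curve, the abelian integral of a regular differential is given by termwise integration~\cite[\S3]{KRZ}. Hence $\log[Z(w)-\infty]=(F_m(w))_m$, where $F_m$ is the formal primitive of $\Omega_m$ vanishing at $0$.

\begin{lemma}\label{local}
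The coefficients of $F_m$ lie in $\cO_q$ and tend to $0$. Modulo $q$,
\[ F_m'\equiv w^{m-1},\qquad F_m\equiv\frac{w^m-w^q}{m}. \]
If $w\in\cO_q$ and $w^2-1\in\cO_q^*$, then $\delta[Z(w)-\infty]=2\sum_mF_m(w)+\psi(c)w^q$.
\end{lemma}
\begin{proof}
Integrating the term $\binom{-1/2}{n}q^nH^nw^{m-1}$ introduces odd denominators $N\le2qn+q-2$. For $n\ge2$ we have $N<q^n$, except when $q=3$ and $n=2$; there $\binom{-1/2}{2}=3/8$ supplies the missing factor $3$. So these terms vanish modulo $q$, and tend to $0$. For $n=1$ the only denominator divisible by $q$ is $N=q$. It arises from the term $w^{q-m}/(q-m)$ of $\frac12\ell(w^2)$, and contributes $-w^q/m$. This gives the claims on $F_m$.

Modulo $q^2$,
\[ h(Z(w))=\frac{1-Y}{1+Y}\equiv\frac{w^q-1-qH/2}{w^q+1+qH/2}
=\frac{(w-1)^q-q(\ell(w)+H/2)}{(w+1)^q+q(\ell(-w)+H/2)}. \]
Expanding $(1-w)^q(1+w)^q$ gives $\ell(w^2)\equiv(1+w^q)\ell(w)+(1-w^q)\ell(-w)$. Hence
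\begin{align*}
\psi(h(Z(w)))&=-\frac{\ell(w)+H/2}{w^q-1}-\frac{\ell(-w)+H/2}{w^q+1}=\ell(w)-\ell(-w)+\mu w^q\\
&=2\sum_m\frac{w^m}{m}+\mu w^q=2\sum_mF_m(w)+\Big(\mu+2\sum_m\frac1m\Big)w^q .
\end{align*}
Finally $2\sum_m1/m=\ell(1)-\ell(-1)=-\psi(4)$, and $\mu=\psi(4c)$.
\end{proof}

\begin{lemma}\label{lift}
Let $\phi=(\phi_m)\in\cO_q^g$ and $\pi\in\F$ satisfy $\phi_1\equiv\pi-\pi^q$. Then there is $R\in J(K_q)$ with $\log R=\phi$ and $\delta(R)=2\sum_m\phi_m+\psi(c)\pi^q$.
\end{lemma}
\begin{proof}
We may work at one prime $\fq$, with residue field $k$. The vectors $(w^m)_m$, for $w\in k\setminus\{\pm1\}$, generate $k^g$ as an additive group. Indeed, if the $a_m\in k$ are not all zero, then $\mathrm{Tr}_{k/\F_q}(\sum a_mw^m)$ is a non-zero polynomial in $w$ of degree at most $(q-2)q^{f-1}<q^f-2$.

So there are integers $n_w$ with $\sum_wn_ww^m=m\phi_m+\pi^q$ in $k$ for every $m$. In particular $\sum n_ww=\pi$. Choose lifts of the $w$ and put $R_1=\sum n_w[Z(w)-\infty]$. By Lemma~\ref{local}, $R_1$ has the required value of $\delta$, and $\log R_1\equiv\phi\pmod q$.

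Next choose integral $w_1,\dots,w_g$ whose squares are distinct and different from $1$ in $k$. For integral $b_i$, the point $R_2=\sum_i[Z(w_i+qb_i)-Z(w_i)]$ has $\delta(R_2)=0$. The coordinates of $q^{-1}\log R_2$ are integral power series in the $b_i$, congruent to $\sum_iw_i^{m-1}b_i$. This linear system is invertible, being of Vandermonde type. By Hensel's lemma we can arrange that $\log R_2=\phi-\log R_1$. Take $R=R_1+R_2$.
\end{proof}

\subsection{Proof of the Proposition}
Let $\cJ=\varprojlim J(K_q)/q^nJ(K_q)$. This is a finitely generated $\Z_q$-module through which $\log$ and $\delta$ factor. By (\ref{H0}), $\dim\cJ^-[q]=d$. Let $\Gamma\subset\cJ^-$ be the $\Z_q$-span of the points $G-\bar G$ with $G\in J(K)$, and put
\[ \Gamma'=\{R\in\cJ^-:\ q^nR\in\Gamma\text{ for some }n\}. \]
Each element of $\Gamma$ is congruent modulo $q\Gamma$ to some $G-\bar G$. If this lies in $q\cJ$, then it equals $qG'$ with $G'\in J(K)$, by Lemma~\ref{divide}, and so $2(G-\bar G)=q(G'-\bar G')$. Thus $\Gamma\cap q\cJ=q\Gamma$. It follows that $R\in\cJ^-$ and $qR\in\Gamma$ imply $R\in\Gamma+\cJ^-[q]$. So the finite group $\Gamma'/\Gamma$ can be generated by $d$ elements. Since $\delta(\Gamma)=0$ by (\ref{vanish}),
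\begin{equation}\label{bound}
\dim\delta(\Gamma')\le d .
\end{equation}

Write $Z_0=Z(w)$, so that $w^{-q}\equiv1-2u_0$. Since $w^{-2q}\equiv1-4u_0(1-u_0)$, the residue of $w^2$ is real, and $w^2-1$ is a unit. Extracting the $q$-th root of $u_i(1-u_i)/(u_0(1-u_0))$ gives
\[ \frac{v_i}{v_0}\equiv1+q^{r-1}\xi_i\,\frac{1-2u_0}{u_0(1-u_0)}\pmod{q^r}. \]
As $dw=\frac12w(w^2-1)\,dV/V$, we have $Z_i=Z(w_i)$ with
\[ w_i\equiv w+q^{r-1}E\xi_i\pmod{q^r},\qquad E=\frac{(w^2-1)\,w^{1-q}}{2u_0(1-u_0)}\in\F^* . \]
The element $E$ is real. By the hypothesis on $Z_0$, the point $G_i=[Z_i-Z_0]-\overline{[Z_i-Z_0]}$ lies in $\Gamma$. By Lemma~\ref{local} and $2(r-1)\ge r$,
\begin{equation}\label{tangent}
\log G_i\equiv q^{r-1}E(\xi_i-\bar\xi_i)\,(w^{m-1})_m\pmod{q^r}.
\end{equation}
Now define
\[ W=\{\pi\in\F^-:\pi-\pi^q\in E\,\Xi\},\qquad \Delta(\pi)=2B(\pi-\pi^q)+\psi(c)\pi^q, \]
where $B=\sum_mw^{m-1}=(w^{q-1}-1)/(w^2-1)$. The map $\Delta$ is an $\F_q$-linear endomorphism of $\F^-$, because $B$ and $\psi(c)$ are real.

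Let $\pi\in W$. By (\ref{tangent}), some integral combination $G$ of the $G_i$ has $\log G=q^{r-1}\phi$, with $\bar\phi=-\phi$ and $\phi_m\equiv(\pi-\pi^q)w^{m-1}$. Lemma~\ref{lift} gives a point $R$ with $\log R=\phi$ and $\delta(R)=\Delta(\pi)$. Replacing $R$ by $\frac12(R-\bar R)\in\cJ^-$ changes neither value. Then $q^{r-1}R-G$ is torsion, so $R\in\Gamma'$. Therefore (\ref{bound}) yields
\begin{equation}\label{key}
\dim\Delta(W)\le d .
\end{equation}

In case (a), $w$ does not lie in $\F_q$ modulo any $\fq$, so $B$ is a unit. In each residue field, $\Delta$ is then a polynomial of degree at most $q$ with non-zero linear term, and its kernel has dimension at most $1$. An element of $\F^-$ is determined by its residues at one prime $\fq$ above each of the $s-d$ primes of $K^+$ over $q$. So the kernel of $\Delta$ on $\F^-$ has dimension at most $s-d$, and $\dim W\le s$. Also $\dim\Xi\le\dim W$, since $W$ is the preimage of $E\,\Xi$ under an endomorphism of $\F^-$.

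If $f$ is even, then $d=0$. Now $\Delta(W)=0$, and by (\ref{dimd}) the map $\pi\mapsto\pi-\pi^q$ takes $W$ onto $E\,\Xi$. The image of $W$ in each residue field has dimension at most $1$, and hence so does that of $\Xi$.

In case (b), $w\equiv1/3$, so $B=0$ and $E\in\F_q^*$. Moreover $\psi(c)=\psi(-2)$ is a non-zero element of $\F_q$. Thus $\Delta$ is injective, and $\dim W\le d$. So $W$ is the space in (\ref{dimd}), which is the assertion. \qed

\section{Solution of $U_p=p^ez^q$}\label{lucas}
Take a solution of (\ref{Up}), with $t=t_0+q^r\tau$ as in Lemma~\ref{three}. For distinct residues $i,j,k$ modulo $p$, put
\[ u_{ijk}(t)=\frac{(\ze^j-\ze^k)(1-\ze^it)}{(\ze^j-\ze^i)(1-\ze^kt)},\qquad\text{so that}\quad
1-u_{ijk}(t)=\frac{(\ze^k-\ze^i)(1-\ze^jt)}{(\ze^j-\ze^i)(1-\ze^kt)}. \]
Let $u_0=u_{ijk}(t_0)$. Differentiating $\log(u/(1-u))$ shows that
\begin{equation}\label{xi}
u_{ijk}(t)\equiv u_0+q^r\tau\,u_0(1-u_0)\,\eta_{ij}\pmod{q^{r+1}},\qquad
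\eta_{ij}=\frac{\ze^j-\ze^i}{(1-\ze^it_0)(1-\ze^jt_0)} .
\end{equation}

Suppose that $i,j,k$ are non-zero and that $c=u_0(1-u_0)$ is a real unit. For $u=u_{ijk}(t)$, the number $u(1-u)/c$ generates the $q$-th power of an ideal, by (\ref{ideal}). It is also congruent to $1$ modulo $q^2$. So it is a $q$-th power in $K$, by Lemma~\ref{class}(b).

Consequently all such triples with the same $u_0$ give points of $C(K)$ near $Z_0=(u_0,1)$. The space $\Xi$ is $c$ times the span of the elements $\eta_{ij}-\bar\eta_{ij}$. In each case below, $u_0$ does not lie in $\F_q$ modulo any $\fq$, so part (a) of the Proposition applies.

\subsection{$t_0=0$}\label{zero}
Use the triples $(a+1,a-1,a)$ with $2\le a\le(p-1)/2$. Each has $u_0=1/(1+\ze)$ and $c=1/(2+\theta)$, and
\[ \eta_{ij}-\bar\eta_{ij}=(\ze^{-1}-\ze)(\ze^a+\ze^{-a}). \]
These elements are independent over $\F_q$. Hence $(p-3)/2\le s=(p-1)/f$. This forces $p\le5$ if $f\ge4$, and $p\le7$ if $f=3$. Both are excluded, so $t_0\neq0$.

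\subsection{$t_0=\pm1$, with $f$ even}
Here $\bar\eta_{ij}=-\eta_{ij}$. In each case two different triples have the same value of $u_0$, as direct substitution shows:
\[
\begin{array}{c|c|c|c|c}
t_0&\text{triples}&u_0&c&\text{ratio of the }\eta_{ij}\\ \hline
-1&(1,3,-3),\ (1,2,-1)&1+\theta&-\theta(1+\theta)&\eta_{13}/\eta_{12}=\theta/(\theta-1)\\
1&(1,2,-1),\ (3,2,1)&-1-\theta&-(1+\theta)(2+\theta)&\eta_{12}/\eta_{32}=-1-\theta
\end{array}
\]
The numbers $\theta$, $1+\theta$, $2+\theta$ are cyclotomic units. Neither ratio lies in $\F_q$ modulo $\fq$, because $\theta$ does not. So the image of $\Xi$ in each residue field has dimension $2$, contrary to the Proposition. We conclude that (\ref{Up}) has no solutions when $f$ is even.

\subsection{Proof of Theorem~\ref{T1}}
The roots $x,y$ are non-zero coprime integers with $|x|\ne|y|$. Write $n=pm$, $X=x^m$ and $Y=\pm y^m$, taking the upper sign for $U_n$ and the lower for $V_n$. The term in question is the product of the positive integer $\Phi=(X^p-Y^p)/(X-Y)$ and a divisor of $X-Y$. Every prime factor of $\Phi$ other than $p$ is $\equiv1\pmod p$ and does not divide $X-Y$. Also $p^2\nmid\Phi$. If the term equals $kz^q$, then $\Phi$ is a $q$-th power or $p$ times one. So $X,Y$ solve (\ref{Up}), which is impossible. \qed

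\section{Solution of $x^p+y^p=z^q$}\label{ferm}
Assume the hypotheses of Theorem~\ref{T2}; the order $f$ may now be odd. Change the sign of $y$, so that $x^p-y^p=z^q$. Then $x\ne\pm y$ and (\ref{Up}) holds. In addition, every prime other than $p$ divides $x-y$ to a power divisible by $q$. By Section~\ref{zero}, $t_0=\pm1$.

\subsection{$t_0=-1$}
We may now use the index $0$. Let $u_a=u_{a,0,-a}(t)$ for $a=1$ and $a=q$. Both triples have $u_0=-1$, and (\ref{xi}) gives
\[ \xi_a=\tau\,\frac{\ze^a-1}{\ze^a+1}\in\F^- . \]

The valuations of $u_1(1-u_1)$ away from $\fp$ are divisible by $q$. By Lemma~\ref{class}(c), it lies in $\gamma K^{*q}$ with $\gamma$ a unit outside $\fp$, and we may replace $\gamma$ by the real number $c=(\gamma\bar\gamma)^{(q+1)/2}$. Its Galois conjugate $u_q(1-u_q)$ has the same valuation at $\fp$, and both are $\equiv-2\pmod{q^2}$. By Lemma~\ref{class}(b), their quotient is a $q$-th power.

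So $u_1$ and $u_q$ give points of $C(K)$. Further, $-2/c$ has a $q$-th root $v_0$ in $K_q$, which is real by uniqueness. Apply part (b) of the Proposition with $Z_0=(-1,v_0)$. The space $\Xi$ contains $\xi_1-\xi_q=\xi_1-\xi_1^q$, which is non-zero because $\ze^q\ne\ze$ in $\F$. This is a contradiction.

\subsection{$t_0=1$}
Here $q^2\mid x-y$, and we use a form of Kummer's descent; compare~\cite[Ch.~9]{Wa} and~\cite{Mi}. Let $M=K^+(\om+\om^{-1})$. This field is totally real, and $[L:M]=4$. Its completions above $q$ have ramification index $(q-1)/2$, so they do not contain $\om$. Let $\nu$ denote any valuation above $q$, normalized by $\nu(q)=1$. If $\nu(a-1)>q/(q-1)$, then $a$ has a unique $q$-th root $b$ in the completion, and $\nu(b-1)=\nu(a-1)-1$.

Let $\mathcal B$ be the set of $\be\in M$, $\be\neq1$, such that
\begin{itemize}
\item[(i)] $\nu(\be-1)\ge2$ for every $\nu$;
\item[(ii)] at each prime $\fP\nmid pq$ of $M$ where $\be^q-1$ has positive valuation, that valuation is divisible by $q$.
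\end{itemize}
Our solution gives an element of $\mathcal B$. For $a=1,2$ put
\[ n_a=\frac{(x-\ze^ay)(x-\ze^{-a}y)}{2-\ze^a-\ze^{-a}}=xy+\frac{(x-y)^2}{2-\ze^a-\ze^{-a}} . \]
Then $n_1/n_2-1$ is $(x-y)^2/n_2$ times a unit outside $p$, so $\nu(n_1/n_2-1)\ge4$. By (\ref{ideal}) and Lemma~\ref{class}(b), $n_1/n_2=\be^q$ with $\be\in K^+$, and (i) holds. Away from $p$, the number $n_2$ is integral and prime to $x-y$, so (ii) holds too.

It remains to show that $\mathcal B$ is empty. For $\be\in\mathcal B$, let $\Sigma(\be)$ be the finite set of primes $\fP\nmid q$ of $M$ at which $\be^q-1$ has positive valuation. Choose $\be$ with $\Sigma(\be)$ as small as possible. For $1\le i\le g=(q-1)/2$, put
\[ \la_i=2-\om^i-\om^{-i},\qquad N_i=\frac{(\be-\om^i)(\be-\om^{-i})}{\la_i}=\be+\frac{(\be-1)^2}{\la_i}. \]
Then $\be^q-1=q(\be-1)N_1\cdots N_g$. The $\la_i$, and their differences, are units outside $q$. Consider a prime $\fP\nmid q$. If $\be$ has a pole at $\fP$, then $(\be-1)^2$ and all the $N_i$ have the same valuation there. Otherwise $\be-1,N_1,\dots,N_g$ are integral at $\fP$, and at most one of them vanishes.

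We claim that there are two indices $i\ne j$ for which $N_i$ and $N_j$ vanish at no prime above $p$. The residue field at such a prime is $\F_p(\om+\om^{-1})$. If some $N_i$ vanishes there, this field contains $\om$, so the order $f'$ of $p$ modulo $q$ is odd. In that case $f'\ge3$ by Lemma~\ref{class}(d), so $q\geq7$, and $M$ has $g/f'$ primes above $p$. Each excludes at most one index, which leaves at least $2g/3\ge2$. If no $N_i$ vanishes above $p$, all $g\ge2$ indices are available. This proves the claim.

For such $i,j$, the quotient $N_i/N_j$ is a unit above $pq$, and by (ii) its other valuations are divisible by $q$. Also
\begin{equation}\label{step}
\frac{N_i}{N_j}-1=\frac{\la_j-\la_i}{\la_i\la_j}\cdot\frac{(\be-1)^2}{N_j},
\end{equation}
and this has $\nu$-valuation at least $4-2/(q-1)>3$. By Lemma~\ref{class}(b), $N_i/N_j=\be'^{\,q}$ with $\be'\in M$, and $\be'\neq1$ satisfies (i). By (\ref{step}), $\Sigma(\be')$ consists of the primes $\fP\nmid q$ at which $\be-1$ vanishes. At these primes the valuation of $\be'^{\,q}-1$ is twice that of $\be^q-1$. So $\be'\in\mathcal B$ and $\Sigma(\be')\subset\Sigma(\be)$.

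By minimality the two sets are equal. Hence $N_1$ vanishes at no prime $\fP\nmid q$. Together with (i), this shows that
\[ \varepsilon=\frac{\be-\om}{1-\om\be} \]
is a unit of $L$. Since $\be$ is totally real, all conjugates of $\varepsilon$ have absolute value $1$, so $\varepsilon$ is a root of unity. But
\[ \varepsilon-1=\frac{(1+\om)(\be-1)}{1-\om\be} \]
has valuation at least $2-1/(q-1)>1$ above $q$. This forces $\varepsilon=1$, that is, $\be=1$. The contradiction completes the proof of Theorem~\ref{T2}. \qed

\medskip\noindent
{\bf Remark.} Apart from Lemma~\ref{three}, condition (\ref{size}) was used only to ensure that $f\ge3$ and $(p,f)\ne(7,3)$. For any other regular pair with these two properties, the theorems therefore hold once it is checked that (\ref{first}) has no solution $t,b\in\F_q$ with $t\ne0,\pm1$.

\begin{thebibliography}{99}
\bibitem{BM} B.~Bartolom\'e and P.~Mih\u{a}ilescu, Semilocal approximations and the Fermat--Catalan and further popular Diophantine norm equations, preprint, 2021.
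\bibitem{BT1} A.~Bremner and N.~Tzanakis, Lucas sequences whose 12th or 9th term is a square, J. Number Theory 107 (2004).
\bibitem{BT2} A.~Bremner and N.~Tzanakis, On squares in Lucas sequences, J. Number Theory 124 (2007).
\bibitem{BT3} A.~Bremner and N.~Tzanakis, Lucas sequences whose $n$th term is a square or an almost square, Acta Arith. 126 (2007).
\bibitem{BMS} Y.~Bugeaud, M.~Mignotte and S.~Siksek, Classical and modular approaches to exponential Diophantine equations I, Ann. of Math. 163 (2006).
\bibitem{CK} I.~Chen and A.~Koutsianas, A modular approach to Fermat equations of signature $(p,p,5)$ using Frey hyperelliptic curves, preprint, 2022.
\bibitem{Co} J.~H.~E.~Cohn, On square Fibonacci numbers, J. London Math. Soc. 39 (1964).
\bibitem{DS} S.~Dahmen and S.~Siksek, Perfect powers expressible as sums of two fifth or seventh powers, Acta Arith. 164 (2014).
\bibitem{DG} H.~Darmon and A.~Granville, On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$, Bull. London Math. Soc. 27 (1995).
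\bibitem{DM} H.~Darmon and L.~Merel, Winding quotients and some variants of Fermat's Last Theorem, J. reine angew. Math. 490 (1997).
\bibitem{Fa} D.~K.~Faddeev, Invariants of divisor classes for the curves $x^k(1-x)=y^l$ in an $l$-adic cyclotomic field, Trudy Mat. Inst. Steklov 64 (1961).
\bibitem{KRZ} E.~Katz, J.~Rabinoff and D.~Zureick-Brown, Uniform bounds for the number of rational points on curves of small Mordell--Weil rank, Duke Math. J. 165 (2016).
\bibitem{La} S.~Lang, Cyclotomic Fields I and II, Springer, 1990.
\bibitem{Mc} W.~McCallum, On the method of Coleman and Chabauty, Math. Ann. 299 (1994).
\bibitem{Mi} P.~Mih\u{a}ilescu, A cyclotomic investigation of the Catalan--Fermat conjecture, arXiv:math/0702766.
\bibitem{PS} B.~Poonen and M.~Stoll, Most odd degree hyperelliptic curves have only one rational point, Ann. of Math. 180 (2014).
\bibitem{RG} A.~Ratcliffe and B.~Grechuk, Generalised Fermat equation: a survey of solved cases, arXiv:2412.11933.
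\bibitem{RM} P.~Ribenboim and W.~McDaniel, The square terms in Lucas sequences, J. Number Theory 58 (1996).
\bibitem{St} M.~Stoll, Chabauty without the Mordell--Weil group, in: Algorithmic and Experimental Methods in Algebra, Geometry, and Number Theory, Springer, 2017.
\bibitem{Wa} L.~Washington, Introduction to Cyclotomic Fields, 2nd ed., Springer, 1997.
\bibitem{An1} A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences, arXiv:2612.27652, Introduction.
\bibitem{An2} Ten existential witnesses for the integers in the rationals, arXiv:2612.50279, \S3.1.
\end{thebibliography}
\end{document}
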